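\documentclass[a4paper,10pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{loanthm}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{convention}{Convention}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\conj}{\mathrm{Conj}}
\DeclareMathOperator{\RF}{RF}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lcm}{lcm}

\title{A gap theorem for effective conjugacy separability.}
\author{Claude}
\date{Autonomous unpublished manuscript}

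\begin{document}
\sloppy
\maketitle

\begin{abstract}
The conjugacy separability function $\conj_H$ of a finitely generated group $H$ measures how large a finite quotient must be to tell apart two non-conjugate elements of given length. Der\'e and Vandeputte proved that it is a power of the logarithm when $H$ is virtually abelian. We show that no other group comes close to this: if $\conj_H(n)\prec n^\alpha$ for some $\alpha<1$, then $H$ is virtually abelian. In that case $\conj_H(n)\simeq\ln^k(n)$, and we identify $k$ as a weighted Helly number. Among virtually polycyclic groups the gap extends up to $n^3$, which is optimal.

The main step is a gap theorem for the residual finiteness function: every finitely generated group with $\RF_H(n)\prec n^\alpha$ for some $\alpha<1$ is virtually nilpotent. Here the threshold $1$ is optimal. This completes the proof of a conjecture of Der\'e and Matthys.
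\end{abstract}

\section{Introduction}
A group $H$ is residually finite if each non-trivial element survives in a finite quotient. It is conjugacy separable if any two non-conjugate elements stay non-conjugate in a finite quotient. For finitely presented groups, these properties allow one to solve the word problem and the conjugacy problem by searching through the finite quotients. How far the search has to go for elements of length at most $n$ is recorded by the residual finiteness function $\RF_H(n)$ of Bou-Rabee \cite{BR10} and by the conjugacy separability function $\conj_H(n)$ of Lawton, Louder and McReynolds \cite{LLM}. We refer to \cite{survey} for an overview.

Exact values of $\conj_H$ are scarce, and our starting point is the following one.

\begin{loanthm}[Der\'e--Vandeputte \cite{DV24}]\label{thm:DV}
If $H$ is finitely generated and virtually abelian of Hirsch length $h$, then $\conj_H(n)\simeq\ln^k(n)$ for an integer $0\leq k\leq h$.
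\end{loanthm}

For nilpotent groups that are not virtually abelian, $\conj_H$ lies between $n^3$ and a polynomial \cite{DP}, and the best upper bounds are in \cite{DV26}. For finitely generated groups in general, we are not aware of any result that says which groups have a slowly growing $\conj_H$. Our main result shows that the conclusion of Theorem \ref{thm:DV} characterises virtually abelian groups, and that it follows from a much weaker bound with no assumption on the structure of $H$.

\begin{theorem}\label{thm:main}
For a finitely generated group $H$, the following are equivalent:
\begin{enumerate}
\item $\conj_H(n)\prec n^\alpha$ for some $\alpha<1$;
\item $\conj_H(n)\simeq\ln^k(n)$ for some integer $k\geq0$;
\item $H$ is virtually abelian.
\end{enumerate}
If they hold, then $k$ is the number $k(H)$ of Definition \ref{def:critical}.
\end{theorem}

The formula for $k(H)$ is simpler than the two given in \cite{DV24}, and we prove it independently. It lets us determine exactly which exponents occur, see Corollary \ref{cor:triples}.

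The heart of the matter is a statement about $\RF_H$. Der\'e and Matthys conjectured that a finitely generated group is virtually nilpotent if and only if $\RF_H$ is a power of the logarithm \cite[Conjecture 1]{DM2step}. The forward implication was proved by Der\'e, Matthys and Vandeputte \cite{DMV}. The converse was known for linear groups \cite{BRM} and for the variant in which only solvable quotients are allowed \cite{BR11}. For virtually solvable minimax groups it was known with a linear lower bound \cite[Theorem 7.1]{DMminimax}. The possible slow growth rates are also the subject of Bradford's questions in \cite[Section 1]{GAGTA}. We prove the converse for all groups, with the best possible exponent.

\begin{theorem}\label{thm:RF}
If $H$ is a finitely generated group with $\RF_H(n)\prec n^\alpha$ for some $\alpha<1$, then $H$ is virtually nilpotent. The bound on $\alpha$ cannot be raised, since
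$$\frac{n}{\ln(n)}\prec\RF_{\ZZ\wr\ZZ}(n)\prec n\ln^3(n).$$
\end{theorem}

The proof uses the classification of finite simple groups. For $\conj_H$, the threshold in Theorem \ref{thm:main} cannot be raised beyond $3$, because the integral Heisenberg group has $\conj_H(n)\simeq n^3$ by \cite{Pen}. We reach this value for virtually polycyclic groups.

\begin{theorem}\label{thm:poly}
If $H$ is virtually polycyclic and not virtually abelian, then $\conj_H(n)\succ n^3$.
\end{theorem}

We do not know whether Theorem \ref{thm:poly} holds for all finitely generated groups, so the best threshold in Theorem \ref{thm:main} is only located between $1$ and $3$. Even for free groups, the best lower bound known to us is the one of order $n^{3/2-o(1)}$ inherited from $\RF_H$ \cite{BT}. Note also that the general lower bounds contained in Theorems \ref{thm:main} and \ref{thm:RF} hold for infinitely many $n$, whereas that of Theorem \ref{thm:poly} holds for all $n$.

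Section \ref{sec:prelim} collects background on separability and on finite groups. In Section \ref{sec:strategy} we define $k(H)$ and reduce Theorem \ref{thm:main} to the other results. Sections \ref{sec:reduction} and \ref{sec:solvable} prove the first part of Theorem \ref{thm:RF}. Sections \ref{sec:lower} and \ref{sec:upper} compute $\conj_H$ for virtually abelian groups. Section \ref{sec:width} treats $\ZZ\wr\ZZ$ and polycyclic groups.

\section{Preliminaries}\label{sec:prelim}
\subsection{Separability}
Throughout, $H$ is a group with a fixed finite generating set and word norm $\norm{\cdot}$. An element or subgroup of $H$ \textbf{dies} in a quotient if its image is trivial, and \textbf{survives} otherwise.

\begin{definition}
The number $\RF_H(n)$ is the least $m$ such that every non-trivial element of norm at most $n$ survives in a quotient of order at most $m$. The number $\conj_H(n)$ is the least $m$ such that any two non-conjugate elements of norm at most $n$ have non-conjugate images in a quotient of order at most $m$. If no such $m$ exists, the value is $\infty$.
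\end{definition}

We write $f\prec g$ if $\max(1,f(n))\leq C\max(1,g(Cn))$ for some $C$ and all $n$, and $f\simeq g$ if $f\prec g$ and $g\prec f$. Up to $\simeq$, both functions are independent of the generating set. It is immediate that $\RF_H\leq\conj_H$, and that $\RF_{H_0}\prec\RF_H$ for every finitely generated subgroup $H_0\leq H$.

We use two standard consequences of the prime number theorem for arithmetic progressions. First, $\lcm(1,\dots,n)\leq e^{O(n)}$. Second, for fixed $a$ and any positive integer $z$, there is a prime $p\equiv1\bmod a$ with $p\nmid z$ and $p=O(1+\ln z)$.

\subsection{Finite groups}
Write $\omega(L)$ for the largest order of an element of a finite group $L$.

\begin{loanthm}\label{thm:finite}
Let $T$ range over the non-abelian finite simple groups.
\begin{enumerate}
\item \textup{(\cite{Glasby})} A solvable group of order at most $m$, where $m\geq2$, has derived length at most $\delta(m)=\lceil3\log_2\log_2m+9\rceil$. Note that $4^{\delta(m)}=m^{o(1)}$.
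\item \textup{(\cite[Chapter 5]{KL})} $\abs{\Out(T)}=O(\ln\abs T)$.
\item \textup{(\cite{Vdovin})} Unless $T\cong\mathrm{PSL}_2(q)$, every abelian subgroup of $T$ has order less than $\abs T^{1/3}$. Since $\omega(\mathrm{PSL}_2(q))\leq q+1$, we have $\omega(T)\leq2\abs T^{1/3}$ in all cases.
\item \textup{(\cite{BrT})} For every $\varepsilon>0$, all connected Cayley graphs of $T$ have diameter $O_\varepsilon(\abs T^\varepsilon)$.
\item \textup{(Zelmanov, see \cite{VL})} There are only finitely many finite groups with a given number of generators and a given exponent.
\end{enumerate}
\end{loanthm}

We call a finite group $L$ \textbf{monolithic} if it has a unique minimal normal subgroup and this subgroup is non-abelian. This subgroup, the socle, has the form $T^s$ with $T$ simple, and $L$ embeds in $\Aut(T)\wr\Sym(s)$.

\begin{lemma}\label{lem:radical}
A normal subgroup $U$ of a finite group $Q$ that dies in every monolithic quotient of $Q$ is solvable.
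\end{lemma}
\begin{proof}
Otherwise $Q$ has a non-abelian chief factor $X/Y$ with $X\leq U$. The group $Q/C_Q(X/Y)$ is monolithic, and its socle is the image of $X$.
\end{proof}

The last bound in the next lemma is of the kind proved by Bors \cite{Bors}.

\begin{lemma}\label{lem:orders}
Let $\varepsilon>0$. Every sufficiently large monolithic group $L$, with socle $T^s$, satisfies
$$\omega(L)\leq\abs L^{2\varepsilon}\qquad\text{or}\qquad s<2/\varepsilon\ \text{ and }\ \omega(L)\leq\abs L^{\varepsilon}\omega(T)^s.$$
In particular, $\omega(L)\leq\abs L^{1/3+o(1)}$.
\end{lemma}
\begin{proof}
By Landau's theorem $\omega(\Sym(s))=e^{o(s)}$, and $60^s\leq\abs L$. So for large $L$, each $x\in L$ has a power $x^j\in\Aut(T)^s$ with $1\leq j\leq\abs L^{\varepsilon/2}$. If $s\geq2/\varepsilon$, the order of $x^j$ divides $\abs{\Aut(T)}=O(\abs T^2)=O(\abs L^\varepsilon)$, which gives the first alternative. Otherwise we use that $x^{j\abs{\Out(T)}}\in T^s$ and that $\abs{\Out(T)}\leq\abs L^{\varepsilon/2}$ for large $L$. For the last statement, note that $\omega(T)^s\leq2^s\abs L^{1/3}$.
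\end{proof}

\section{Strategy for the Main Result}\label{sec:strategy}
We begin by describing the exponent.

\begin{convention}
In this section and in Sections \ref{sec:lower} and \ref{sec:upper}, unless stated otherwise, $H$ is virtually abelian. We fix a free abelian normal subgroup $M$ of finite index and rank $h$, written additively, and put $G=H/M$. The conjugation action on $V=M\otimes\QQ$ is written $y\cdot v$, and $V^x$ is the subspace fixed by $x$.
\end{convention}

Let $V=V_1\oplus\cdots\oplus V_l$ be the decomposition into isotypic components over $\QQ$. The irreducible constituents of $V_i\otimes\CC$ are Galois conjugate, so they have a common dimension $d_i$. For $u\in V$ with components $u_i\in V_i$ and for $K\subset\{1,\dots,l\}$, put
$$u_K=\sum_{i\in K}u_i,\qquad d(K)=\sum_{i\in K}d_i.$$

\begin{definition}\label{def:critical}
A set $K\subset\{1,\dots,l\}$ is \textbf{critical} if there are $x\in H$ and $u,v\in V^x$ such that $u_K$ and $v_K$ lie in different orbits of the centraliser $C_H(x)$, while $u_J$ and $v_J$ lie in the same orbit for every proper subset $J$ of $K$. We let $k(H)$ be the maximum of $d(K)$ over all critical sets, with $k(H)=0$ if $H$ is finite.
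\end{definition}

Each set $\{y\in C_H(x)\mid y\cdot u_i=v_i\}$ is empty or a coset. The definition says that these sets, for $i\in K$, form a minimal family with empty intersection. So $k(H)$ is a weighted form of the Helly dimension that Domokos introduced in invariant theory \cite{Domokos}.

\begin{theorem}\label{thm:exponent}
If $H$ is finitely generated and virtually abelian, then $\conj_H(n)\simeq\ln^{k(H)}(n)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorems \ref{thm:RF}, \ref{thm:poly} and \ref{thm:exponent}]
Let $H$ be any finitely generated group. Theorem \ref{thm:exponent} gives $(3)\Rightarrow(2)$ and the value of $k$, and $(2)\Rightarrow(1)$ is trivial. If (1) holds, then $\RF_H(n)\prec n^\alpha$, so $H$ is virtually nilpotent by Theorem \ref{thm:RF}. It is then virtually abelian by Theorem \ref{thm:poly}.
\end{proof}

For an infinite virtually abelian group, $\RF_H(n)\simeq\ln^r(n)$ with $r=\max_id_i$ by \cite{DMab}. We can now say exactly how the two exponents are related.

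\begin{corollary}\label{cor:triples}
There is an infinite finitely generated virtually abelian group of Hirsch length $h$ with $\RF_H(n)\simeq\ln^r(n)$ and $\conj_H(n)\simeq\ln^k(n)$ if and only if the integers $r,k,h$ satisfy $1\leq r\leq k\leq h$.
\end{corollary}
\begin{proof}
Singletons are critical (take $x=1$ and $v=0$) and $\sum_id_i\leq h$, so the inequalities are necessary.

Conversely, write $k=d_1+\cdots+d_s$ with $d_1=r$ and $1\leq d_i\leq r$. Let $G_0$ be the product of the groups of signed permutation matrices of sizes $d_1,\dots,d_s$, acting on $\ZZ^k$. Let $P\leq G_0$ consist of the tuples of signs $(\epsilon_1,\dots,\epsilon_s)$ with product $1$, acting as scalars on the blocks. Put
$$H=\big((\ZZ^k\times\FF_2[G_0/P])\rtimes G_0\big)\times\ZZ^{h-k}.$$
The blocks give absolutely irreducible components $V_1,\dots,V_s$. The basis element $x\in\FF_2[G_0/P]$ given by the trivial coset acts trivially on $V$, and $C_H(x)$ acts on $V$ through $P$. Take $u=(u_1,\dots,u_s)$ with all $u_i\neq0$, and $v=(-u_1,u_2,\dots,u_s)$. These show that $\{1,\dots,s\}$ is critical. The remaining component, if present, has trivial action, so it belongs to no critical set with more than one element. Hence $k(H)=k$.
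\end{proof}

To prove Theorem \ref{thm:exponent} we view conjugation as an affine action. Fix $x\in H$ and let $C$ be the centraliser of $xM$ in $G$. Put $A=M/(1-x)M$, and write $[w]$ for the class of $w\in M$. If $y\in H$ has image $c\in C$, then
$$y(wx)y\inv=(y\cdot w+\partial(y))x,\qquad\text{where }\partial(y)=yxy\inv x\inv\in M.$$
For $y\in M$ this equals $(w+(1-x)y)x$. So $A$ parametrises the $M$-conjugacy classes in the coset $Mx$, and $C$ acts on $A$ by the affine maps $c*[w]=[y\cdot w+\partial(y)]$. Any element that conjugates one member of $Mx$ to another modulo a subgroup of $M$ has its image in $C$. This proves the following lemma.

\begin{lemma}\label{lem:affine}
Let $N\leq M$ be normal in $H$. Then $wx$ and $w'x$ are conjugate in $H/N$ if and only if $c*[w]-[w']$ lies in the image of $N$ in $A$ for some $c\in C$. The stabiliser of $[w]$ in $C$ is the image of $C_H(wx)$.
\end{lemma}

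Let $\pi:V\to V^x$ be the average over $\langle xM\rangle$. It commutes with $C$ and with the projections to the $V_i$. It induces a map $\pi:A\to V^x$ whose kernel is the torsion subgroup.

Finally we indicate how Theorem \ref{thm:RF} is proved. A sublinear bound on $\RF_H$ forces every short word that dies in all small quotients to be trivial in $H$. Such a word then dies in all large quotients as well. This restricts the large quotients, which makes it cheaper to build the next word. We use this feedback twice: once to show that $H$ is virtually solvable, and once along its derived series.

\section{Reduction to solvable groups}\label{sec:reduction}
In this section and the next, $H$ is any finitely generated group with $\RF_H(n)\prec n^\alpha$, where $0<\alpha<1$. Fix $\gamma>0$ such that $\beta=1+3\gamma<1/\alpha$. There is then a constant $C_0$ such that every non-trivial $w\in H$ survives in a finite quotient $Q$ with
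\begin{equation}\label{eq:hyp}
\abs Q^\beta\log_2\abs Q\leq C_0\norm w.
\end{equation}

\begin{proposition}\label{prop:virtsolv}
The group $H$ is virtually solvable.
\end{proposition}

We use iterated commutators, as in the construction of short laws for finite groups \cite{BRM,KM,Thom}. The new difficulty is that they may be trivial in $H$, so we work with normal subgroups instead of single words. The \textbf{balanced commutator of depth $j$} of normal subgroups $U_1,\dots,U_{2^j}$ is $U_1$ if $j=0$. For $j>0$ it is the commutator of the balanced commutators of the first and the second half of the list. It is a normal subgroup contained in every $U_i$. Its derived subgroup is a balanced commutator of depth $j+1$ of the same subgroups, each taken twice.

The next lemma is a version of an argument of Milnor; compare \cite[Section 3]{EMST}.

\begin{lemma}\label{lem:short}
Let $W$ be a balanced commutator of depth $j$ of subgroups that are each normally generated by elements of norm at most $a$, where $a\geq1$. In any non-trivial finite quotient $Q$, the image of $W$ is generated by images of elements of $W$ of norm at most $4^{j+1}a\log_2\abs Q$.
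\end{lemma}
\begin{proof}
Put $\nu=\log_2\abs Q$. For a subset $X$ of $H$, let $Q_i\leq Q$ be generated by the images of the elements $gxg\inv$ with $x\in X$ and $\norm g\leq i$. This chain has at most $\nu$ strict inclusions, and $Q_i=Q_{i+1}$ implies that $Q_i$ is normal. So conjugators of norm at most $\nu$ suffice to generate the normal closure of the image of $X$.

We show by induction that the bound $a_j=4^j(a+3\nu)-\nu$ works. For $j=0$ this is what we just proved. The commutator of two normal subgroups is normally generated by the commutators of their generators, so in depth $j+1$ the bound $4a_j+2\nu\leq a_{j+1}$ works. Finally, $a+3\nu\leq4a\nu$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $W$ be as in Lemma \ref{lem:short}. If $W$ dies in all quotients of order at most $m$ and $4^{j+1}aC_0\leq m^\beta$, then $W=1$.
\end{lemma}
\begin{proof}
Suppose not. Let $w\in W$ be non-trivial of minimal norm, and take $Q$ as in \eqref{eq:hyp}. Since $W$ survives in $Q$, Lemma \ref{lem:short} and the minimality of $w$ give $\norm w\leq4^{j+1}a\log_2\abs Q$. By \eqref{eq:hyp} we get $\abs Q\leq m$, a contradiction.
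\end{proof}

Let $\mu(m)$ be the maximum of $\omega(L)$ over the monolithic quotients $L$ of $H$ with $\abs L\leq m$, and $\mu(m)=1$ if there are none. The next lemma carries information from small quotients to all quotients.

\begin{lemma}\label{lem:transfer}
Let $m$ be sufficiently large. If $g\in H$ satisfies $\norm g\,\mu(m)^3\leq m^{1+2\gamma}$, then $g$ has order at most $\mu(m)$ in every monolithic quotient of $H$.
\end{lemma}
\begin{proof}
We may assume $g\neq1$. Put $\mu=\mu(m)$ and $j=\lceil\log_2\mu\rceil$. Let $U_i$ be the normal closure of $g^{\min(i,\mu)}$ for $1\leq i\leq2^j$, and let $W_0$ be the balanced commutator of these subgroups.

In a monolithic quotient of order at most $m$, some $U_i$ dies, and hence so does $W_0$. By Lemma \ref{lem:radical}, $W_0$ has solvable image in every quotient of order at most $m$. By Theorem \ref{thm:finite}(1), its $\delta(m)$-th derived subgroup $W$ dies in all of these. Now $W$ is a balanced commutator of depth $j+\delta(m)$ with $a=\mu\norm g$, and for large $m$,
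$$4^{j+\delta(m)+1}aC_0\leq16\,C_0\,4^{\delta(m)}\mu^3\norm g\leq m^\beta.$$
So $W=1$ by Lemma \ref{lem:vanish}.

Let $L$ be any monolithic quotient. If all $U_i$ survived in $L$, their images would contain the socle. As the socle is perfect, so would the image of $W$. Hence $g^i$ dies in $L$ for some $1\leq i\leq\mu$.
\end{proof}

\begin{lemma}\label{lem:bounded}
The function $\mu$ is bounded.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:orders}, $\mu(m)^3\leq m^{1+\gamma}$ for large $m$. So Lemma \ref{lem:transfer} applies to all $g$ with $\norm g\leq m^\gamma$, and shows that their orders are at most $m$. Thus, uniformly in $g\neq1$ and in the monolithic quotient $L$,
\begin{equation}\label{eq:polyorder}
\text{the order of $g$ in $L$ is }O(\norm g^{1/\gamma}).
\end{equation}

Next we show that $\mu(m)=m^{o(1)}$. Let $L$ be a monolithic quotient with socle $T^s$. Let $H_1\leq H$ consist of the elements whose image normalises the first factor $T$ and acts on it by an inner automorphism. Its index is at most $s\abs{\Out(T)}=O(\ln^2\abs L)$, so by Schreier's lemma it is generated by elements of norm $O(\ln^2\abs L)$. The action on the first factor gives a surjection $H_1\to T$, which factors through the image of $H_1$ in $L$. By Theorem \ref{thm:finite}(4), each element of $T$ is the image of some $g\in H_1$ with $\norm g\leq\abs L^{o(1)}$. Now \eqref{eq:polyorder} gives $\omega(T)\leq\abs L^{o(1)}$, and Lemma \ref{lem:orders} gives $\omega(L)\leq\abs L^{o(1)}$, as claimed.

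It follows that for large $m$, Lemma \ref{lem:transfer} applies to all $g$ with $\norm g\leq2m$. Every element of a quotient of order at most $2m$ is the image of such a $g$. Therefore $\mu(2m)\leq\mu(m)$ for all large $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:virtsolv}]
By Lemma \ref{lem:bounded}, the monolithic quotients of $H$ have bounded exponent. By Theorem \ref{thm:finite}(5), some normal subgroup $H_0$ of finite index dies in all of them. By Lemma \ref{lem:radical}, $H_0$ has solvable image in every finite quotient, so its $\delta(m)$-th derived subgroup dies in all quotients of order at most $m$. As $H_0$ is finitely generated and $4^{\delta(m)}=m^{o(1)}$, Lemma \ref{lem:vanish} shows that this derived subgroup is trivial for large $m$.
\end{proof}

\section{Solvable groups}\label{sec:solvable}
We now finish the proof of the first part of Theorem \ref{thm:RF}.

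\begin{proposition}\label{prop:virtnilp}
The group $H$ is virtually nilpotent.
\end{proposition}

We need the following result, in the form stated in \cite[Theorem 1.2]{BdC}.

\begin{loanthm}[Groves \cite{Groves}]\label{thm:groves}
A finitely generated virtually solvable group that is not virtually nilpotent has a finite index subgroup with a homomorphism to the affine group $\mathbb K\rtimes\mathbb K^\times$ of some field $\mathbb K$, whose image is not virtually nilpotent.
\end{loanthm}

Call a polynomial \textbf{ternary} if it is non-zero and all its coefficients lie in $\{-1,0,1\}$.

\begin{lemma}\label{lem:poly}
For each $m\geq2$ there is a ternary polynomial $p_m$ of degree $O(m\ln m)$ with the following property. If $Q$ is a group of order at most $m$, $B$ is a normal subgroup of $Q$ and $t\in Q$, then $p_m(t)$ annihilates $B/[B,B]$, where $t$ acts by conjugation.
\end{lemma}
\begin{proof}
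There are $2^D$ polynomials of degree less than $D$ with coefficients in $\{0,1\}$. Their remainders modulo $X^e-1$ take at most $(D+1)^e$ values, and $\sum_{e\leq\sqrt m}e\leq m$. We have $2^D>(D+1)^m$ for a suitable $D=O(m\ln m)$. So two of the polynomials have the same remainder for every $e\leq\sqrt m$. Let $p_m$ be their difference.

The $\ZZ[X]$-module generated by an element of $B/[B,B]$ is isomorphic to a ring $\ZZ[X]/I$ of order at most $\abs B$. Since $B$ acts trivially, $X$ is a unit of this ring whose order $e$ divides $\abs{Q/B}$. Also $e\leq\abs B$, so $e^2\leq m$. Hence $p_m\in(X^e-1)\subset I$.
\end{proof}

Fix $t\in H$ and add it to the generating set. For $b\in H$ and a ternary polynomial $f=\sum_{i=0}^Df_iX^i$, define
$$b^f=b^{f_0}\,(tb^{f_1}t\inv)\cdots(t^Db^{f_D}t^{-D}).$$
The powers of $t$ telescope, so $\norm{b^f}\leq3(D+1)\norm b$. For a list $F=(f^{(1)},\dots,f^{(s)})$ of ternary polynomials, let $b^F$ be the result of applying them one after the other. The \textbf{cost} of $F$ is the product of the numbers $3(\deg f^{(i)}+1)$, so that $\norm{b^F}\leq\mathrm{cost}(F)\norm b$. If $b$ lies in a normal subgroup $U$, then so does $b^F$. On $U/[U,U]$ this operation is multiplication by $\prod_if^{(i)}(t)$.

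Applying $p_m$ once for each term of the derived series would cost too much. The next lemma shows that each term can in fact be removed at polylogarithmic cost.

\begin{lemma}\label{lem:cheap}
Suppose that $H$ is solvable, with derived series $H=H^{(0)}\geq\cdots\geq H^{(d)}=1$. For each $i$ and all large $m$ there is a list $F_{i,m}$ of cost $(\ln m)^{O(1)}$ such that, for every $b\in H^{(i)}$, the element $b^{F_{i,m}}$ dies in all quotients of order at most $m$.
\end{lemma}
\begin{proof}
We use downward induction, starting with the empty list for $i=d$. Suppose the statement holds for $i+1$. Put $m'=\lceil(\ln m)^{1/\gamma}\rceil$, and let $F$ be the list consisting of $p_{m'}$ followed by $F_{i+1,m'}$. For large $m$ its cost is at most $(m')^{1+\gamma}$.

Let $b\in H^{(i)}$. In a quotient of order at most $m'$, the image of $b^{p_{m'}}$ lies in the image of $H^{(i+1)}$ by Lemma \ref{lem:poly}. So $b^F$ dies in every such quotient. If moreover $\norm b\leq4^{i+1}\log_2m$, then $\norm{b^F}=O((m')^{1+2\gamma})$. For large $m$ this gives $C_0\norm{b^F}\leq(m')^\beta$, and \eqref{eq:hyp} forces $b^F=1$.

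Now let $Q$ be a quotient of order at most $m$, and let $B$ be the image of $H^{(i)}$. The subgroup $H^{(i)}$ is a balanced commutator of depth $i$ of copies of $H$. By Lemma \ref{lem:short}, $B$ is generated by images of elements $b\in H^{(i)}$ with $\norm b\leq4^{i+1}\log_2m$. These satisfy $b^F=1$, and $F$ acts on $B/[B,B]$ as an endomorphism, so $F$ annihilates $B/[B,B]$. Thus for \emph{every} $b\in H^{(i)}$, the image of $b^F$ lies in the image of $H^{(i+1)}$. We can therefore take $F_{i,m}$ to be $F$ followed by $F_{i+1,m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:virtnilp}]
Suppose not. The hypothesis on $\RF_H$ passes to subgroups of finite index. By Proposition \ref{prop:virtsolv} and Theorem \ref{thm:groves}, we may thus assume that $H$ is solvable and that there is a homomorphism $\rho:H\to\mathbb K\rtimes\mathbb K^\times$ whose image is not virtually nilpotent. The image is not abelian, so some $b\in H^{(1)}$ maps to a translation by $z\neq0$. The projection of the image to $\mathbb K^\times$ is finitely generated and infinite, so some $t\in H$ projects to an element $\lambda$ of infinite order.

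After replacing $t$ by a power, no ternary polynomial vanishes at $\lambda$. This is clear if $\lambda$ is transcendental over the prime field. Otherwise $\lambda$ lies in a number field. By Kronecker's theorem some absolute value of this field has $\abs\lambda>1$, and it suffices to arrange that $\abs\lambda\geq2$.

Apply Lemma \ref{lem:cheap} with this $t$. The element $b^{F_{1,m}}$ has norm $(\ln m)^{O(1)}$ and dies in all quotients of order at most $m$. By \eqref{eq:hyp} it is trivial for large $m$. But $\rho$ maps it to the translation by $z\prod_{f\in F_{1,m}}f(\lambda)\neq0$, a contradiction.
\end{proof}

\section{Lower bound}\label{sec:lower}
We return to virtually abelian groups, with the notation of Section \ref{sec:strategy}, and prove one half of Theorem \ref{thm:exponent}. The test elements have the same shape as those in \cite[Section 5]{DV24}.

\begin{proposition}\label{prop:lower}
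If $K$ is critical, then $\conj_H(n)\succ\ln^{d(K)}(n)$.
\end{proposition}

Put $M_i=M\cap V_i$. An estimate of the following type underlies the lower bound in \cite{DMab}; we give a direct proof.

\begin{lemma}\label{lem:index}
There is a constant $D>0$ with the following property. If $N\leq M_i$ is $G$-invariant of finite index and a prime power $q$ divides the exponent of $M_i/N$, then $\abs{M_i/N}\geq q^{d_i}/D$.
\end{lemma}
\begin{proof}
Choose a basis of $M_i$. For a linear form $\psi$ on $V_i\otimes\CC$ with coordinates $\psi_j$, let $B(\psi)$ be the matrix with rows $\psi\circ g$, for $g\in G$. If $\psi\neq0$, the rows span a non-zero submodule of the dual of $V_i\otimes\CC$, so $B(\psi)$ has rank at least $d_i$. The $d_i\times d_i$ minors are therefore integer polynomials in the $\psi_j$ without a non-trivial common zero. By the Nullstellensatz there are positive integers $D$ and $e$ such that every $D\psi_j^e$ lies in the ideal they generate over $\ZZ$.

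Let $q$ be a power of $p$. Choose an integral $\psi$ that induces a surjection $M_i/N\to\ZZ/q\ZZ$. Some $\psi_j$ is prime to $p$, so the $p$-part of the greatest common divisor of the minors divides $D$. This greatest common divisor is the product $s_1\cdots s_{d_i}$ of the first $d_i$ invariant factors of $B(\psi)$. The map $M_i\to(\ZZ/q\ZZ)^{\abs G}$ given by $B(\psi)$ vanishes on $N$, and its image has order at least $\prod_{j\leq d_i}q/\gcd(q,s_j)\geq q^{d_i}/D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Take $x,u,v$ as in Definition \ref{def:critical}. We may assume that $u=u_K$ and $v=v_K$ and, after scaling, that all $u_i$ and $v_i$ lie in $M$. Put $\Lambda=\lcm(1,\dots,n)$ and
$$a_n=(\Lambda u)x,\qquad b_n=(\Lambda v)x.$$
These elements have norm $e^{O(n)}$.

For large $n$ they are not conjugate. Indeed, suppose $c*[\Lambda u]=[\Lambda v]$ with $c\in C$. Applying $\pi$ gives $\Lambda(c\cdot u-v)=-\pi(c*0)$. The right side takes finitely many values, so $c\cdot u=v$ once $n$ is large. Then $c*0=0$, so $c$ lies in the image of $C_H(x)$ by Lemma \ref{lem:affine}. This contradicts the choice of $u$ and $v$.

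Let $Q$ be a finite quotient in which $a_n$ and $b_n$ are not conjugate, and let $N$ be the kernel of $M\to Q$. For $i\in K$, choose $y\in C_H(x)$ with $y\cdot u_{K\setminus\{i\}}=v_{K\setminus\{i\}}$. Then $ya_ny\inv b_n\inv=\Lambda(y\cdot u_i-v_i)$ lies in $\Lambda M_i$ but not in $N$. So the exponent of $M_i/(N\cap M_i)$ is divisible by a prime power larger than $n$. By Lemma \ref{lem:index}, this group has order at least $n^{d_i}/D$.

The projection $V\to V_i$ is given by a central idempotent $e_i\in\QQ[G]$ with $\abs Ge_i\in\ZZ[G]$. Hence the kernel of
$$\bigoplus_{i\in K}M_i/(N\cap M_i)\to M/N$$
is annihilated by $\abs G$, and so has order at most $\abs G^h$. It follows that $\abs Q$ is at least a constant times $n^{d(K)}$. As $\conj_H$ is non-decreasing, the proposition follows.
\end{proof}

\section{Upper bound}\label{sec:upper}
In this section we complete the proof of Theorem \ref{thm:exponent}.

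\begin{proposition}\label{prop:upper}
We have $\conj_H(n)\prec\ln^{k(H)}(n)$.
\end{proposition}

As in \cite[Sections 4 and 6]{DV24}, we exclude some conjugators with a bounded modulus and the others with primes of logarithmic size. In the next two lemmas, $x\in H$ is fixed and $A$, $C$, $\pi$ are as in Section \ref{sec:strategy}.

\begin{lemma}\label{lem:stab}
There is a finite set of positive integers $m$, each with $mA$ torsion-free, with the following property. For every $a\in A$ there are an $m$ in this set and a point $a_0\in A$ whose stabiliser in $C$ equals $\{c\in C\mid c*a\in a+mA\}$.
\end{lemma}
\begin{proof}
We first claim that each $m$ has a multiple $m'$ such that, for every subgroup $P\leq C$, any point that is fixed by $P$ modulo $m'A$ is congruent modulo $mA$ to a fixed point of $P$. Consider the affine map $\Theta:A\to A^{\abs P}$ given by $\Theta(a)=(c*a-a)_{c\in P}$. If a class $a+mA$ contains no fixed point of $P$, then $\Theta(a+mA)$ is a coset that does not contain $0$, in a finitely generated abelian group. It is therefore disjoint from $m'A^{\abs P}$ for some $m'$. There are finitely many classes and subgroups, and a common multiple proves the claim.

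Let $m_0$ be the order of the torsion subgroup of $A$, and put $m_{j+1}=m_j'$. Given $a$, let $P_j$ be its stabiliser modulo $m_jA$. These subgroups decrease, so $P_j=P_{j+1}$ for some $j<\abs C$. By the claim, $P_j$ fixes some $a_0\in a+m_jA$. The stabiliser of $a_0$ fixes $a$ modulo $m_jA$, so it equals $P_j$. Thus the set $\{m_0,\dots,m_{\abs C}\}$ works.
\end{proof}

\begin{lemma}\label{lem:prime}
Let $Y\subset M$ consist of at most $\abs G$ elements $z$, each of norm $O(n)$ and with $\pi(z)_i\neq0$. Then $M$ has a $G$-invariant subgroup $N_i$ of index $O(\ln^{d_i}n)$ such that $Y$ is disjoint from $(1-x)M+N_i$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a primitive $\abs G$-th root of unity and put $\mathcal O=\ZZ[\zeta]$. By Brauer's theorem, an irreducible constituent of $V_i\otimes\CC$ can be realised on $\QQ(\zeta)^{d_i}$. Choose a $G$-invariant $\mathcal O$-lattice $W\subset\mathcal O^{d_i}$ of full rank. As a $\QQ[G]$-module, $W\otimes\QQ$ is isotypic of the same type as $V_i$. So if $\theta_1,\dots,\theta_s$ is a basis of $\mathrm{Hom}_G(M,W)$, no element of $M$ with non-zero $i$-th component is killed by all $\theta_j$.

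For $z\in Y$ put $z'=\abs G\pi(z)\in M$. The polynomial $\sum_jX^j\theta_j(z')$ is non-zero and has at most $s$ roots. Hence for some integer $1\leq\xi\leq s\abs G+1$, the map $\theta=\sum_j\xi^j\theta_j$ satisfies $\theta(z')\neq0$ for all $z\in Y$.

Choose a non-zero coordinate in $\mathcal O$ of each $\theta(z')$. The product of the field norms of these coordinates is a non-zero integer of size $n^{O(1)}$. Take a prime $p\equiv1\bmod\abs G$ of size $O(\ln n)$ that does not divide it, and a prime ideal $\mathfrak p$ of $\mathcal O$ above $p$. Then $\mathcal O/\mathfrak p=\FF_p$, and $\theta(z')\notin\mathfrak pW$ for all $z\in Y$. The subgroup $N_i=\theta\inv(\mathfrak pW)$ has index at most $\abs{W/\mathfrak pW}=p^{d_i}$. Finally, $\abs G\pi$ is given by an element of $\ZZ[G]$ that kills $(1-x)M$. So $z\in(1-x)M+N_i$ would imply $z'\in N_i$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
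Fix a transversal of $M$ in $H$, and consider two non-conjugate elements of norm at most $n$. If their images in $G$ are not conjugate, we are done. Otherwise, after conjugating one of them by an element of the transversal, they are $wx$ and $w'x$, where $x$ lies in the transversal and $w,w'\in M$ have norm $O(n)$.

Apply Lemma \ref{lem:stab} to $[w]$. This gives a bounded integer $m$ and a point $[w_0]$, whose stabiliser we call $P$. If $c*[w]-[w']\notin mA$ for all $c\in C$, then $H/mM$ separates the two classes by Lemma \ref{lem:affine}. Otherwise we conjugate $w'x$ by another element of the transversal to arrange that $[w']\in[w]+mA$. For $c\in C$, let $z_c\in M$ be a representative of $c*[w]-[w']$ of norm $O(n)$. Then $[z_c]\in mA$ if and only if $c\in P$.

Put $u=\pi(w-w_0)$ and $v=\pi(w'-w_0)$. For $c\in P$, the class $[z_c]$ is a non-zero element of the torsion-free group $mA$. Since $c$ fixes $[w_0]$, we get
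$$c\cdot u-v=\pi(z_c)\neq0.$$
The element $x_0=w_0x$ has $V^{x_0}=V^x$, and $C_H(x_0)$ has image $P$. So $u$ and $v$ lie in different $C_H(x_0)$-orbits. Let $K$ be minimal under inclusion such that $u_K$ and $v_K$ lie in different orbits. Then $K$ is critical, and for each $c\in P$ there is an $i\in K$ with $\pi(z_c)_i\neq0$.

For $i\in K$, let $N_i$ be given by Lemma \ref{lem:prime} for $Y=\{z_c\mid c\in P,\ \pi(z_c)_i\neq0\}$. Put $N=mM\cap\bigcap_{i\in K}N_i$. No $z_c$ with $c\in C$ lies in $(1-x)M+N$, so $H/N$ separates the two classes. Its order is $O(\ln^{d(K)}n)$, and $d(K)\leq k(H)$.
\end{proof}

\section{Width of the gap}\label{sec:width}
It remains to prove the second part of Theorem \ref{thm:RF}, and Theorem \ref{thm:poly}. We use the Siegel--Walfisz theorem, which gives the prime number theorem for progressions up to $y$ uniformly for moduli $O(\ln y)$. We also use the Brun--Titchmarsh inequality: for a prime $\ell$ and $y\geq2\ell$, there are at most $2y/((\ell-1)\ln(y/\ell))$ primes $p\leq y$ with $p\equiv1\bmod\ell$. See \cite{MV} for both. We write $\Phi_e$ for the $e$-th cyclotomic polynomial.

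\begin{proposition}
We have $n/\ln(n)\prec\RF_{\ZZ\wr\ZZ}(n)\prec n\ln^3(n)$.
\end{proposition}
\begin{proof}
Write $\ZZ\wr\ZZ=\ZZ[X^{\pm1}]\rtimes\langle t\rangle$. The polynomial $p_m$ of Lemma \ref{lem:poly} is a non-trivial element of norm $O(m\ln m)$ that dies in all quotients of order at most $m$. This proves the lower bound.

For the upper bound, an element of norm at most $n$ outside $\ZZ[X^{\pm1}]$ survives in a cyclic quotient of order $O(\ln n)$. So let $f\in\ZZ[X^{\pm1}]$ be non-zero of norm at most $n$. Its exponents lie in $[-n,n]$, and the absolute values of its coefficients sum to at most $n$.

Put $E=\lceil\sqrt n\ln n\rceil$ and $R=\lceil4\ln E\rceil$, with $n$ large. By Siegel--Walfisz, for each $1\leq j\leq R$ there are at least $E/(2\ln E)$ integers $e\in(E,2E]$ for which $je+1$ is prime. This gives at least $2E$ pairs $(j,e)$. Call $e$ good if it occurs in at least two pairs. There are at least $E/R$ good values, and each has $\deg\Phi_e$ at least a constant times $E/\ln\ln E$. The sum of these degrees exceeds $2n$, so $\Phi_e\nmid f$ for some good $e$.

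Let $p_1,p_2\leq2RE+1$ be distinct primes congruent to $1$ modulo $e$, and let $\zeta$ be a primitive $e$-th root of unity. Suppose that $f$ vanishes at all elements of order $e$ in both $\FF_{p_1}^\times$ and $\FF_{p_2}^\times$. Then $\Phi_e$ divides $f$ modulo both primes, so $f(\zeta)/(p_1p_2)$ is a non-zero algebraic integer. All its conjugates have absolute value at most $n/E^2<1$, which is impossible. Hence $f$ survives in a quotient $\FF_{p_i}\rtimes\ZZ/e\ZZ$, of order $O(RE^2)=O(n\ln^3n)$.
\end{proof}

For Theorem \ref{thm:poly}, it suffices to find for each large prime $\ell$ two non-conjugate elements of norm $O(\ell)$ that are conjugate in all quotients of order at most $c\ell^3$, with $c>0$ fixed. The first case below adapts the argument for nilpotent groups in \cite{Pen,DP}. The structure theory we use can be found in \cite{Segal}.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
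\emph{Case 1: $H$ has a non-abelian torsion-free nilpotent normal subgroup $N$.} Choose $x$ in the second centre of $N$ and $y\in N$ with $z=yxy\inv x\inv\neq1$. For large primes $\ell$, the element $z$ is not an $\ell$-th power in the free abelian group $Z(N)$. Suppose $gx^\ell g\inv=zx^\ell$ with $g\in H$. Roots are unique in the torsion-free nilpotent group $N/Z(N)$, so $gxg\inv=z'x$ with $z'\in Z(N)$. Then $z=(z')^\ell$, a contradiction. So $x^\ell$ and $zx^\ell$ are not conjugate.

In a quotient of order less than $\ell^3$, the image of $N$ is nilpotent with abelian Sylow $\ell$-subgroup. The image of $z$ thus has order prime to $\ell$, and equals that of $z^{j\ell}$ for some $j$. As $y^jx^\ell y^{-j}=z^{j\ell}x^\ell$, the two elements become conjugate.

\emph{Case 2: there is no such subgroup.} Then $H$ is not virtually nilpotent. By Mal'cev's theorem, $H$ has a torsion-free normal subgroup of finite index whose derived subgroup $A$ is nilpotent. By assumption $A$ is free abelian, say of rank $d$. Choose a normal subgroup $H_1\geq A$ of finite index in $H$ with $H_1/A$ free abelian.

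Some $t\in H_1$ acts on $A$ by a map $\tau$ with an eigenvalue $\lambda$ that is not a root of unity. Otherwise, suitable powers of generators of $H_1/A$ would act by commuting unipotent maps, and $H$ would be virtually nilpotent. After replacing $t$ by a power, no ternary polynomial vanishes at $\lambda$, as in Section \ref{sec:solvable}. Choose a homomorphism $\theta:A\to\ZZ[\lambda]$ with $\theta\circ\tau=\lambda\theta$, and $a_0\in A$ with $\theta(a_0)\neq0$.

Put $c=1/(20d)$. Let $\mathcal I$ be the set of maximal ideals of $\ZZ[\tau]$ whose residue field has order $q\leq c\ell^2$ with $q\equiv1\bmod\ell$. At most $d$ maximal ideals lie above each prime $p$, and they have $q=p^j$ with $j\leq d$. If $j\geq2$, then $p<\ell$ and $p^j\equiv1\bmod\ell$, which leaves at most $d^2$ primes. Applying Brun--Titchmarsh for $j=1$, we find
$$\sum_{\mathfrak m\in\mathcal I}\ln\abs{\ZZ[\tau]/\mathfrak m}\leq(4dc+o(1))\ell<\tfrac{\ell}{2}\ln2$$
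for large $\ell$. By the pigeonhole principle there is a ternary polynomial $f$ of degree less than $\ell/2$ with $f(\tau)\in\mathfrak m$ for all $\mathfrak m\in\mathcal I$. Put $a=(\tau-1)^2f(\tau)a_0$. By the telescoping in Section \ref{sec:solvable}, $a$ has norm $O(\ell)$. We claim that $t^\ell$ and $at^\ell$ are the elements we need.

Suppose first that $gt^\ell g\inv=at^\ell$ with $g\in H$. Since $H_1/A$ is torsion-free abelian, $gtg\inv=a't$ with $a'\in A$, and so $a=\Phi_\ell(\tau)a'$. Applying $\theta$, we see that $\Phi_\ell(\lambda)$ divides the non-zero element $(\lambda-1)^2f(\lambda)\theta(a_0)$ of $\ZZ[\lambda]$. Let $\mathcal M>1$ be the Mahler measure of $\lambda$. The field norm of this element is $O(\ell^d\mathcal M^{\ell/2})$. On the other hand, the field norm of $\lambda^\ell-1=(\lambda-1)\Phi_\ell(\lambda)$ has absolute value $\mathcal M^{\ell+o(\ell)}$, a classical consequence of Gelfond's theorem \cite[Chapter 1]{EW}. For large $\ell$ this is a contradiction.

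Now let $Q$ be a quotient of order at most $c\ell^3$, and let $\bar A$ be the image of $A$. Conjugating $t^\ell$ by $a'\in A$ multiplies it by $(1-\tau^\ell)a'$. So it suffices to show that $a$ vanishes in $B=\bar A/(\tau^\ell-1)\bar A$. The $\ell$-part of $B$ has order at most $\ell^2$, and $\tau$ acts trivially on its composition factors. It is therefore killed by $(\tau-1)^2$. The part of order prime to $\ell$ splits as $B_0\oplus B_1$, where $\tau-1$ is zero on $B_0$ and invertible on $B_1$.

If $B_1\neq0$, then $\tau$ has order $\ell$ on each composition factor of $B_1$, so these factors have order congruent to $1$ modulo $\ell$. Moreover $\ell$ divides $\abs{Q/\bar A}$, so $\abs{B_1}\leq c\ell^2$. There is thus only one factor, and $B_1\cong\ZZ[\tau]/\mathfrak m$ for some $\mathfrak m\in\mathcal I$. Hence $f(\tau)$ kills $B_1$, and $a$ vanishes in $B$.
\end{proof}

\end{document}
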